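# Smoothing components of some local and compact Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smoothing component of an isolated rational Gorenstein threefold singularity with a simple elliptic or cusp hypersurface section has smooth normalization. There is no restriction on the embedding dimension, and no crepant resolution is required. We deduce the same statement for the Kuranishi spaces of Calabi–Yau and Fano threefolds with such singularities. An example shows that the components themselves need not be normal.

## Introduction

By the Bogomolov–Tian–Todorov theorem, the Kuranishi space of a Calabi–Yau manifold is smooth. This remains true for Calabi–Yau threefolds with isolated canonical complete intersection singularities, but fails for general isolated canonical singularities [Na1, Gr]. The failure is already local: the semi-universal base of the cone over the sextic del Pezzo surface is the union of a line and a plane. It is natural to ask what is left of the theorem for the *smoothing components*, that is, the reduced irreducible components whose general fiber is smooth.

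Let $(X,x)$ be an isolated rational Gorenstein threefold singularity. By a theorem of Reid, its general hypersurface section is Du Val or minimally elliptic. Friedman and Laza [FL1] describe good crepant resolutions of $X$ when the section is simple elliptic or a cusp, and study the first-order deformations of these resolutions. We consider the same class of singularities, but study $\operatorname{Def}(X)$ itself.

Say that $X$ *has a log canonical section* if, for some $t\in\mathfrak m_x$, the surface $\{t=0\}$ has a Du Val, simple elliptic or cusp singularity. The total space of any one-parameter smoothing of a simple elliptic or cusp singularity is an example. The embedding dimension is unbounded in this class.

**Theorem 1.** *If $X$ has a log canonical section, then the normalization of every smoothing component of $\operatorname{Def}(X)$ is smooth.*

The conclusion passes to isolated finite quotients (Corollary 4.5). It also has the following global form.

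**Theorem 2.** *Let $Y$ be a projective threefold with isolated rational Gorenstein singularities, each of which has a log canonical section or is unobstructed. Suppose either that $\omega_Y\cong\mathcal O_Y$ and $H^1(Y;\mathcal O_Y)=0$, or that $\omega_Y^{-1}$ is ample. Then the normalization of every smoothing component of $\operatorname{Def}(Y)$ is smooth.*

The normalization cannot be omitted from Theorem 1.

**Theorem 3.** *The double cover of the cone over the sextic del Pezzo surface, branched along a general hyperplane through the vertex, has a nonnormal smoothing component.*

The closest earlier local result is due to Altmann [Al], who showed that the reduced components are smooth when $X$ is toric. For compact threefolds whose singularities are not complete intersections, the existence of smoothings is studied in [Gr, Na2] and more recently in [Im, Wu]. We are not aware of an earlier smoothness theorem covering smoothings of arbitrary cusps. We make no claim about components without smooth fibers, or about arbitrary minimally elliptic sections.

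As in the theory of small resolutions [KM], we view $X$ as an arc in the deformation space of a surface singularity. That space is now singular, and the problem is to replace it, along the arcs which occur, by an affine space. For a cusp we do so using invariants of the Weyl group generated by the vanishing cycles. The invariant theory comes from Looijenga [Lo1, Lo2] and Kac [Ka], and similar orbit sums are used by Nekrasov and Pestun [NP]. The description of arc spaces of toric varieties and monoids in [BNS] suggested the form of Theorem 1.

Section 1 gives a criterion for smoothness. We verify it for simple elliptic sections in Section 2, and for cusps in Sections 3 and 4. Theorems 2 and 3 are proved in Sections 5 and 6.

**Notation and conventions.** Germs are identified with small good representatives. We write $\operatorname{Def}$ for the base of a semi-universal deformation. Versality includes the property that a classifying map given on a closed subgerm can be extended. Homology and cohomology have complex coefficients unless otherwise indicated, and $\mathbf e(z)=\exp(2\pi iz)$.

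## 1. Deformation theory via a hypersurface section

Let $Z=\{t=0\}$ be the given section. Put $T=\operatorname{Def}(Z)$, embedded in a polydisc, and denote the fibers by $Z_s$. Let $\nu\colon S\to\operatorname{Def}(X)$ be the normalization of a smoothing component.

Extend $t$ to the family over $S$, and add to it a variable linear form in the ambient coordinates. This gives a family of pairs $(X_\sigma,t_\sigma)$ over the normal germ $S'=S\times\mathbb C^m$. Its level surfaces are classified by a map
$$a\colon S'\times\Delta\longrightarrow T,$$
where $\Delta$ is a disc with coordinate $y$. We freely shrink $\Delta$, and then $S'$.

Let $S^\circ\subset S'$ be the set where $X_\sigma$ is smooth and $t_\sigma$ has nondegenerate critical points with distinct values. It is the complement of a proper analytic subset, hence connected. Let $G$ be the union of $S^\circ\times\Delta$ and a sufficiently small open neighborhood of $0\times\Delta^*$. Over $G$ the level surfaces have at most one node.

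**Lemma 1.1.** *(i) A holomorphic function on $G$ extends holomorphically to the origin of $S'\times\Delta$.*

*(ii) An effective Cartier divisor on $G$ disjoint from $0\times\Delta^*$ is defined near the origin by a Weierstrass polynomial in $\mathcal O_{S',0}[y]$.*

*Proof.* In (i), the negative Laurent coefficients on a circle are holomorphic on $S'$ and vanish on $S^\circ$. In (ii), the elementary symmetric functions of the points of the divisor inside a circle are holomorphic and bounded on $S^\circ$. They extend by normality. They vanish at $0$ because the circle may be taken arbitrarily small. ∎

**Definition 1.2.** A *chart* for $a$ is a holomorphic map $b\colon S'\times\Delta\to\mathbb C^N$ together with germs
$$\kappa_g\colon(\mathbb C^N,b(g))\longrightarrow T,\qquad g\in G,$$
such that $a=\kappa_g\circ b$ near $g$. We require that, for $g'$ near $g$, the germ $\kappa_{g'}$ be the germ at $b(g')$ of a representative of $\kappa_g$.

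No germ is required at the origin.

**Proposition 1.3.** *Suppose that $a$ has a chart.*

*(i) The germ $S$ is smooth.*

*(ii) For every holomorphic germ $\dot b\colon(\mathbb C,0)\to\mathbb C^N$, the vector field $d\kappa(\dot b)$ extends to a first-order deformation of the arc $a(0,\cdot)$. Its class in $T^1_X$ lies in $d\nu(T_0S)$.*

*Proof.* Embed $S'$ in a smooth germ $B$, and extend $b$ arbitrarily to $\tilde b\colon B\times\Delta\to\mathbb C^N$. The composite $\tilde a=\kappa\circ\tilde b$ is defined on a neighborhood of $G$ in $B\times\Delta$.

Fix a circle about $0$ in $\Delta$. The negative Laurent coefficients of $\tilde a$ on this circle are holomorphic on a connected neighborhood of $0\in B$. Near a point of $S^\circ$ they vanish, since there $\tilde a$ is defined on the whole closed disc. Hence they vanish identically, and $\tilde a$ extends to the origin. By the identity theorem the extension takes values in $T$ and restricts to $a$.

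Pulling back the family over $T$, we get a deformation of $X$ over $B$ which extends the one over $S=S\times0$. By versality it is classified by a map $r\colon B\to\operatorname{Def}(X)$ extending $\nu$. Since $B$ is irreducible, $r$ maps into the component $\nu(S)$. Its image is not contained in the nonnormal locus, so it lifts to $\tilde r\colon B\to S$. The restriction $\tilde r|_S$ is the identity, because $\nu$ is generically injective.

Thus $S$ is a retract of a smooth germ. It inherits the infinitesimal lifting property, which proves (i). For (ii), apply the same argument to $\tilde b+\varepsilon\dot b$ over $B\times\mathbb C$. ∎

## 2. The case of a simple elliptic section

If $Z$ is Du Val, or simple elliptic of degree at most $5$, then $X$ is Gorenstein of embedding codimension at most $3$, hence unobstructed. Simple elliptic singularities of degree greater than $9$ are not smoothable. So suppose that $Z$ is the cone over a polarized elliptic curve of degree $d$, with $6\le d\le9$.

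We recall the description of $T$ due to Pinkham and Mérindol [Pi, Me]. One may take $T\subset T_{\rm es}\times\mathbb C^d$, invariant under scaling of $\mathbb C^d$. Here $T_{\rm es}$ is the disc parametrizing the cones over polarized curves $(E_\tau,\mathcal L_\tau)$. The quotient $P=(T\setminus T_{\rm es})/\mathbb C^*$ is smooth and projective over $T_{\rm es}$. It parametrizes del Pezzo surfaces with at worst rational double points having $(E_\tau,\mathcal L_\tau)$ as a hyperplane section, and $Z_s$ is the complement of that section.

Restricting line bundles to $E=E_\tau$ identifies $P_\tau$ as follows. Below $h,h'\in\operatorname{Pic}^3E$, $f_i\in\operatorname{Pic}^2E$ and $p_i\in E$.

- For $d=6$, the data are unordered sets $\{h,h'\}$ and $\{f_1,f_2,f_3\}$, each with sum $\mathcal L$. Thus $P_\tau=\mathbb P^1\times\mathbb P^2$.
- For $d=7$, they are $h$ and $p_1+p_2\in|3h-\mathcal L|$. Thus $P_\tau$ is a $\mathbb P^1$-bundle over an elliptic curve.
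- For $d=8$, they are either $h$, or $\{f_1,f_2\}$ with $2f_1+2f_2=\mathcal L$. The components are an elliptic curve and copies of $\mathbb P^1$.
- For $d=9$, the datum is $h$ with $3h=\mathcal L$.

So each component of $P$ is a bundle with fiber $\prod_i\mathbb P^{k_i}$ over a space $P_0$, which is either $T_{\rm es}$ or an elliptic fibration over it. The product may be empty. The $i$th factor is the quotient, by a Weyl group of type $A_{k_i}$, of the variety of $k_i+1$ ordered points with given sum.

**Proposition 2.1.** *In the simple elliptic case, $a$ has a chart.*

*Proof.* The map $a$ induces a map from $G$ to one component of $P$. Its restriction to $0\times\Delta^*$ extends over $y=0$. Choose a small polydisc $O\subset P_0$ about the limit point, in coordinates coming from the universal cover of $P_0$.

For $\sigma\in S^\circ$, the map $\Delta\to P_0$ lifts to the universal cover. After shrinking, it sends the boundary circle into $O$. By the maximum principle it sends the disc into $O$.

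Over $O$, the cone over our component is parametrized by
$$\kappa\colon O\times\prod_i\mathbb C^{k_i+1}\times\mathbb C\longrightarrow T,\qquad (o,(x_i),w)\longmapsto\bigl(\tau(o),\,wF_o((x_i))\bigr),$$
where $F_o$ is multihomogeneous.

In each $\mathbb P^{k_i}$ choose a hyperplane missing the image of the central disc. By Lemma 1.1(ii), its pullback to $G$ is defined by a Weierstrass polynomial. Multiplying affine coordinates by this polynomial lifts $G\to\mathbb P^{k_i}$ to a map $x_i\colon G\to\mathbb C^{k_i+1}\setminus0$. There is then a unique function $w$ on $G$ with $a=\kappa(o,(x_i),w)$. By Lemma 1.1(i), $b=(o,(x_i),w)$ extends to the origin. ∎

## 3. The cusp case: Periods and monodromy

Now let $(Z,p)$ be a cusp. We use the following results of Looijenga [Lo2, Chapters I and III]; see also [EF, Fr].

The cusp lies on a compact Hirzebruch–Inoue surface $\bar Z$, whose only other singularity is the dual cusp $p'$. This surface has a universal deformation, with base $\operatorname{Def}(p)\times\operatorname{Def}(p')$. Keeping $p'$ fixed gives a family $\bar Z_s$ over $T$, in which $\bar Z_s\setminus p'$ retracts onto $Z_s$. Off $p'$ the relative dualizing sheaf has a generator $\omega$.

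If $Z_s$ has at worst rational double points, the minimal resolution of $\bar Z_s$ is a rational surface with an anticanonical cycle $D$ over $p'$. The family over $T$ is universal at $s$ for deformations preserving $D$.

For a smooth fiber $F$, put $H=H_2(F;\mathbb Z)$. Its radical is generated by a class $\delta$, which spans $H_2(\partial F)$. The quotient $\Lambda=H/\mathbb Z\delta\cong D^\perp$ has signature $(1,*)$. Normalize $\omega$ by $\int_\delta\omega=1$. Its periods define a multivalued map $\Pi$ to
$$A=\{\Pi\in\operatorname{Hom}(H,\mathbb C):\Pi(\delta)=1\},$$
an affine space over the complexification of $V=\operatorname{Hom}(\Lambda,\mathbb R)$. The period point of the anticanonical pair is $\mathbf e\circ\Pi$.

For a vanishing cycle $\beta$, put $\beta^\vee=-(\beta,\cdot)\in V$. The corresponding monodromy is
$$s_\beta(\Pi)=\Pi-\Pi(\beta)\beta^\vee .$$
The local Torelli theorem for anticanonical pairs gives:

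**(P1)** Near a smooth fiber, $\Pi\colon T\to A$ is a local isomorphism. Near a fiber with one node and vanishing cycle $\beta$, it induces a local isomorphism $T\to A/s_\beta$.

**Lemma 3.1.** *For small $s$, the surface $\bar Z_s\setminus p'$ contains no compact curve.*

*Proof.* The surface $\bar Z\setminus\{p,p'\}$ is the quotient of $\mathbb H\times\mathbb C$ by real translations and a map $(z_1,z_2)\mapsto(\epsilon z_1,\epsilon^{-1}z_2)$ with $\epsilon>0$. Write $z_k=\xi_k+i\eta_k$ and $h=\eta_1\eta_2$, so that $h\to+\infty$ at $p$.

Choose a smooth function $g$ on $\mathbb R$ with $g'>0$, $h^2g'<2$, and $g=-1/h$ for $h\ge1$. The form
$$\vartheta=2\,d\xi_1/\eta_1+g(h)(\eta_2\,d\xi_1-\eta_1\,d\xi_2)$$
is invariant, and
$$(d\vartheta)^{1,1}=\frac{2-h^2g'}{\eta_1^2}\,d\xi_1\wedge d\eta_1+\eta_1^2g'\,d\xi_2\wedge d\eta_2>0 .$$

Near $p$ we have $\vartheta=d^c(-\log h)$. Replace $-\log h$ there by its regularized maximum with $\|\cdot\|^2-c$, where the norm comes from a local embedding and $c\gg0$.

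Extend $\vartheta$ smoothly to the family, using $d^c\|\cdot\|^2$ near $p$ and the product structure near $p'$. The remaining region is compact, so $(d\vartheta)^{1,1}$ is positive on $\bar Z_s\setminus p'$ for small $s$. Stokes' theorem now excludes compact curves. ∎

By [GHK, §3], a class obtained by parallel transport from a $(-2)$-curve disjoint from $D$, and having trivial period, belongs to the root system generated by the $(-2)$-curves disjoint from $D$. Together with Lemma 3.1, this gives:

**(P2)** Suppose that $Z_s$ has at most one node and that $\Pi(\beta)\in\mathbb Z$ at $s$ for some parallel transport $\beta$ of a vanishing cycle. Then $Z_s$ has a node, whose vanishing cycle is $\pm\beta$ modulo $\delta$.

Write $y=\mathbf e(z)$ on the central punctured disc, and let $\mu$ be its monodromy on $A$.

**Lemma 3.2.** *After shrinking, $\operatorname{Im}\Pi$ lies in one component $C$ of $\{v\in V:v^2>0\}$ throughout $G$. There are $\lambda\in C$ and $\ell\ge1$ such that $\mu^\ell$ is translation by $\ell\lambda$ and, on the central disc,*
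$$\Pi=\lambda z+(\text{a holomorphic function of }y^{1/\ell}).$$

*Proof.* The form $\operatorname{Im}\omega$ is exact on $\partial Z_s$, and we may choose primitives $\chi_s$ which are bounded as $s\to0$. Since $\omega\wedge\omega=0$,
$$(\operatorname{Im}\Pi)^2=\tfrac12\int_{Z_s}\omega\wedge\bar\omega-\int_{\partial Z_s}\chi_s\wedge d\chi_s .$$
The cusp has infinite volume, so this tends to infinity as $s\to0$ by Fatou's lemma. The first assertion follows, by continuity at the nodal fibers.

Take a log resolution of $(X,Z)$. On the strict transform of $Z$, two polar curves of $\omega$ cross. Near the crossing point, $t=z_1z_2^kz_3^{k'}$, and $\omega$ is a unit times $d\log z_2\wedge d\log z_3$. Therefore $(\operatorname{Im}\Pi)^2\ge c(\operatorname{Im}z)^2$ on the central disc, for some $c>0$.

A linear form positive on $C$ turns $\Pi$ into a holomorphic map between upper half-planes. By the Herglotz representation, $\operatorname{Im}\Pi/\operatorname{Im}z$ has a limit $\lambda$ in vertical strips. The estimate gives $\lambda\in C$.

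The linear part of $\mu$ fixes $\lambda$ and preserves a lattice, so it has finite order $\ell$. Thus $\mu^\ell$ is translation by a real vector $\ell\lambda'$. The function $\Pi-\lambda'z$ is single-valued in $y^{1/\ell}$, and its imaginary part is $O(|\log|y||)$. Its singularity is therefore removable, and $\lambda'=\lambda$. ∎

### The root system

Fix a base point near $\partial\Delta$. Let $R\subset H$ be the set of all vanishing cycles of $t_\sigma$, for $\sigma\in S^\circ$. It is independent of $\sigma$ and unaffected by shrinking. The reflections $s_\beta$, $\beta\in R$, generate the monodromy group of $t_\sigma$, which contains $\mu$.

Their linear parts generate a finitely generated discrete reflection group of the hyperbolic space $C/\mathbb R_{>0}$. Choose a chamber whose closure contains $\lambda$. The reflections in its walls are Coxeter generators [Vi], and so are finite in number. The simple roots $\alpha_j\in\Lambda$, taken positive on the chamber, satisfy $\alpha_j^2=-2$ and $(\alpha_i,\alpha_j)\ge0$ for $i\ne j$. Modulo $\delta$, every element of $R$ is conjugate to a simple root. The simple roots may be linearly dependent.

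The vector $\lambda$ lies in the span of the coroots, and $\lambda^2>0$. Hence some connected component $J$ of the Coxeter diagram spans a space containing a vector of positive square. The other components are orthogonal to it, and so span a negative definite subspace $V_1\subset V$.

Accordingly, write $R=R_0\sqcup R_1$ and $A=A_0\times A_1$, with $A_1$ modeled on $V_1\otimes\mathbb C$. The reflections from $R_i$ act only on $A_i$. Those from $R_1$ generate a product $W_1$ of finite and affine Weyl groups.

Let $W$ be the Coxeter group of $J$, acting in the standard way on the free module $\mathbb Z^J$ with basis $e_j$. If $\beta\in R_0$ has image $w\alpha_j$ in $\Lambda$, put $\hat\beta=we_j$. This is well defined, since a reflection determines its root up to sign.

Let $\rho\colon\mathbb C^J\to V_{\mathbb C}$ send $e_j$ to $\alpha_j^\vee$. Lift $s_\beta$ to $A\times\mathbb C^J$ by
$$\tilde s_\beta(\Pi,u)=\bigl(\Pi-\Pi(\beta)\beta^\vee,\ u-\Pi(\beta)\hat\beta\bigr),$$
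where $\hat\beta=0$ for $\beta\in R_1$. These lifts are compatible with conjugation. Let $\widetilde W$ be the group generated by those with $\beta\in R_0$.

The fundamental group of $\Delta$ minus the critical values is free on simple loops. So the monodromy of $t_\sigma$ lifts uniquely to a surjection onto $\widetilde W\times W_1$ which sends every simple loop to the corresponding $\tilde s_\beta$. The lift $\tilde\mu$ of $\mu$ is independent of $\sigma\in S^\circ$.

**Lemma 3.3.** *Choose $\beta_j\in R_0$ over $\alpha_j$, for $j\in J$. Then $\widetilde W=Q\rtimes W$, where $W$ acts through the $\tilde s_{\beta_j}$, and $v\in Q\subset\mathbb Z^J$ acts by translation by $(\rho(v),v)$. Moreover,*
$$Q=\bigoplus_j m_j\mathbb Ze_j,\qquad m_j>0,\qquad c_{ij}:=-\frac{m_j}{m_i}(\alpha_i,\alpha_j)\in\mathbb Z .$$

*Proof.* If $(\alpha_i,\alpha_j)$ is $0$ or $1$, the space $A\times\mathbb C^J$ is the product of the plane spanned by the two lifted coroots and the intersection of the two mirrors. Hence the $\tilde s_{\beta_j}$ satisfy the Coxeter relations.

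Any $\beta\in R_0$ has the form $w\beta_j+k\delta$. Then $\tilde s_\beta$ differs from $\tilde s_{w\beta_j}$ by the translation $-kwe_j$. So $\widetilde W=Q\rtimes W$, with $Q$ generated by $W$-translates of multiples of the $e_j$.

Define $m_j\ge0$ by $Q\cap\mathbb Ze_j=m_j\mathbb Ze_j$. Reflecting $m_je_j$ shows that $m_i$ divides $m_j(\alpha_i,\alpha_j)$. Thus $\bigoplus m_j\mathbb Ze_j$ is $W$-stable and equals $Q$.

Finally $Q\ne0$, because $\tilde\mu^\ell$ is a translation and $\lambda\notin V_1$. Since $J$ is connected, the divisibility relations force all $m_j$ to be nonzero. ∎

## 4. The cusp case: Construction of a chart

On $A_0\times\mathbb C^J$, the function $\zeta=\Pi_0-\rho(u)$ is $\widetilde W$-invariant, where $\Pi=(\Pi_0,\Pi_1)$. We use $(\zeta,u)$ as coordinates. Put
$$\varphi_j=\mathbf e(-u_j/m_j),\qquad q_j=\mathbf e(\Pi(\beta_j)/m_j).$$
These functions are $Q$-invariant. The $j$th simple reflection acts by
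$$\varphi_j\mapsto\varphi_jq_j,\qquad\varphi_i\mapsto\varphi_i\quad(i\neq j),\qquad q_i\mapsto q_iq_j^{-c_{ij}}.$$
This is the action on fundamental weights and simple roots for the generalized Cartan matrix $(c_{ij})$.

For the moment, regard $\varphi$ and $q$ as independent variables. The stabilizer $W^{(j)}$ of $\varphi_j$ is generated by the other simple reflections, and its orbit consists of distinct monomials $\varphi_jq^\gamma$ with $\gamma\in\mathbb N^J$ [Ka, §3.12]. Define
$$\Theta_j=\sum_{w\in W/W^{(j)}}w\varphi_j=\varphi_j\,\theta_j(q).$$

Let $\mathcal R\subset(\mathbb C^*)^J$ be the logarithmically convex hull of the $W$-translates of $\{0<|q_j|<1\}$. It contains $q(\Pi)$ whenever $\operatorname{Im}\Pi\in C$, because $C$ is the convex hull of its open chambers. Put $I=\{j\in J:\lambda(\alpha_j)=0\}$. This subdiagram is of finite type, since $\lambda^\perp$ is negative definite.

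**Lemma 4.1.** *(i) The series $\theta_j$ converge absolutely on $\mathcal R$, and*
$$\det\left(\frac{\partial\Theta_i}{\partial u_j}\right)_{\zeta\ \mathrm{fixed}}=\mathrm{const}\cdot\psi(q)\prod_j\varphi_j\prod_{\gamma}(1-q^\gamma).$$
*Here the constant is nonzero, $\gamma$ runs over the positive real roots, and $\psi$ is a $W$-invariant power series converging on $\mathcal R$.*

*(ii) On the central disc, as $y\to0$, a power series in $q$ converging on $\mathcal R$ tends to the limit of its part supported on $I$. In particular $\psi\to1$.*

*Proof.* The series $\theta_j$ has coefficients $0$ and $1$, so converges on the unit polydisc. By invariance of $\Theta_j$ it converges on the translates of the punctured polydisc, and by convexity on $\mathcal R$. The same holds for the sum of the $q^\gamma$ over positive real roots, since an element of $W$ changes only finitely many terms. Hence $\mathcal D=\prod(1-q^\gamma)$ converges on $\mathcal R$.

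At fixed $\zeta$,
$$\frac{\partial}{\partial u_j}=\frac{2\pi i}{m_j}\Bigl(-\varphi_j\frac{\partial}{\partial\varphi_j}+\sum_ic_{ij}q_i\frac{\partial}{\partial q_i}\Bigr).$$
So the Jacobian is a nonzero constant times $\mathcal J(q)\prod\varphi_j$, where $\mathcal J$ is a power series with constant term $1$.

Both the Jacobian and $\mathcal D\prod\varphi_j$ change sign under simple reflections. Therefore $\mathcal J$ vanishes on $q_j=1$ and on all translates of this divisor. It follows that $\psi=\mathcal J/\mathcal D$ is holomorphic and invariant on $\mathcal R$. It is a power series with constant term $1$. This proves (i).

On the central disc $q_j\to0$ for $j\notin I$, while $q_j$ has a nonzero limit for $j\in I$. In a vertical strip, $\operatorname{Im}\Pi$ is eventually the sum of a positive multiple of $\lambda$ and a vector in a fixed compact subset of $C$. Dominated convergence gives the first assertion of (ii).

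The set of exponents of $\psi$ is $W$-stable and contained in $\mathbb N^J$. The longest element of the Weyl group of $I$ sends a nonzero exponent supported on $I$ to a negative vector. So only the constant term of $\psi$ is supported on $I$. ∎

We next lift the period map to $A\times\mathbb C^J$. The point is to control the lift when critical values collide.

**Lemma 4.2.** *There is a multivalued holomorphic function $u$ on the part of $G$ with smooth fibers, locally bounded near the nodal fibers, such that $(\Pi,u)$ has the lifted monodromy. On the central disc, $\varphi_j$ is $y^{n_j}$ times a unit in $y^{1/\ell}$, with $n_j\ge0$.*

*Proof.* Write the translation $\tilde\mu^\ell$ as $\ell\tilde\lambda$, where $\tilde\lambda=(\lambda,-(m_jn_j)_j)$. The affine map $\tilde\mu-\tilde\lambda$ has finite order. By averaging, there is an affine section $\varsigma\colon A\to A\times\mathbb C^J$ intertwining it with $\mu-\lambda$. Near $0\times\Delta^*$ define $u^0$ by
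$$(\Pi,u^0)=\varsigma(\Pi-\lambda z)+\tilde\lambda z.$$
This has monodromy $\tilde\mu$, and on the central disc it has the asserted form.

Let $O\subset S^\circ$ be a small polydisc. The equivariant, locally bounded lifts of $\Pi$ form a torsor under $\mathcal O^J$ on $O\times\Delta$. Indeed, near a nodal fiber a local lift is $u=\frac12\Pi(\beta)\hat\beta$. The torsor is trivial because $O\times\Delta$ is Stein.

There is a unique lift for which the single-valued function $h=u-u^0$, defined near $\partial\Delta$, involves only negative powers of $y$. By uniqueness these lifts glue over $S^\circ$. We must extend $h$ to a neighborhood of $0\times\Delta^*$.

Fix $j$, and consider the invariant functions
$$\Theta_{j,k}=\sum_w(w\varphi_j)^k=\varphi_j^k\,\theta_j(q^k),\qquad k\ge1.$$
By Lemma 4.1(ii), on the central disc $\theta_j(q^k)$ tends to the $k$th power sum of an absolutely summable sequence $(z_\gamma)$ containing $1$. These power sums do not all vanish, since $\prod(1-\xi z_\gamma)$ is a nonconstant entire function of $\xi$. Choose $k$ for which the limit is nonzero.

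Then $\Theta_{j,k}(\Pi,u^0)$ is $y^{kn_j}$ times a unit on the central disc. After shrinking, it has no zeros near $0\times\Delta^*$. The function $\Theta_{j,k}(\Pi,u)$ is holomorphic on $S^\circ\times\Delta$, and where both are defined
$$\Theta_{j,k}(\Pi,u)=\mathbf e(-kh_j/m_j)\,\Theta_{j,k}(\Pi,u^0).$$
By Lemma 1.1(ii), the left side is a Weierstrass polynomial $f$ times a unit on $S^\circ\times\Delta$.

Consequently $\log\bigl(f/\Theta_{j,k}(\Pi,u^0)\bigr)$ is single-valued on a circle, and the negative part of its Laurent series is $-2\pi ikh_j/m_j$. This formula extends $h_j$ holomorphically over $S'$. At $\sigma=0$ it gives $kn_j=\deg f\ge0$ and $h_j=0$. ∎

By Chevalley's theorem and its exponential analogue [Bo, Chapters V and VI], there is a quotient map $\chi\colon A_1\to A_1/W_1\cong\mathbb C^{\dim V_1}$. Its Jacobian vanishes exactly on the mirrors, to order one. Define the $\widetilde W\times W_1$-invariant map
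$$\Psi=(\zeta,(\Theta_j),\chi)\colon\{(\Pi,u):\operatorname{Im}\Pi\in C\}\longrightarrow\mathbb C^N,\qquad N=\dim A+|J|.$$

**Proposition 4.3.** *In the cusp case, $a$ has a chart with $b=\Psi(\Pi,u)$.*

*Proof.* The functions $b$ and $\psi(q)$ are single-valued and holomorphic on $G$, so they extend to the origin. By Lemma 4.1(ii), $\psi$ has value $1$ there. After shrinking it has no zeros.

By Lemma 4.1(i), the Jacobian of $\Psi$ can then vanish at a value of $(\Pi,u)$ only if $\Pi(\beta)\in\mathbb Z$ for some $\beta\in R$. By (P2), $\Psi$ is a local isomorphism at every smooth fiber.

At a nodal fiber with vanishing cycle $\beta$, (P2) shows that the Jacobian vanishes only on the mirror of $\tilde s_\beta$, and to order one. There $\Psi$ induces a local isomorphism $(A\times\mathbb C^J)/\tilde s_\beta\to\mathbb C^N$.

Define $\kappa_g$ by inverting this local isomorphism, projecting to $A$ or $A/s_\beta$, and inverting the period map by (P1). Since $\Psi$ is invariant, the germ does not depend on the branch of $(\Pi,u)$. These germs satisfy Definition 1.2. ∎

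Propositions 1.3, 2.1 and 4.3 prove Theorem 1. For the global theorem we need one more property of this chart.

**Lemma 4.4.** *Along the central disc, $d\Theta_j$ and $d\chi$ tend to zero. In particular $d\Psi$ is bounded.*

*Proof.* By Lemma 4.1(ii), $d\Theta_j=O(|y|^{n_j})$. So we must show that $n_j>0$.

The invariant product $\prod_w(1-\xi\cdot w\varphi_j)$ is entire in $\xi$, and extends to the origin of $S'\times\Delta$ as in Lemma 1.1(i). Suppose that $n_j=0$. Then its value at the origin has a zero. Choose a circle $|\xi|=r$ which encloses a zero and passes through none. The same holds near the origin.

For small $\sigma\in S^\circ$, the finite nonempty set $\{w\in W/W^{(j)}:|w\varphi_j|>1/r\}$ is therefore unchanged by analytic continuation. So it is $W$-stable. But a proper parabolic subgroup of an infinite irreducible Coxeter group has infinite index [De], a contradiction.

Since $\chi(\Pi_1)$ is holomorphic at the origin, $\Pi_1$ has a limit on the central disc. The preimage under $\chi$ of a small neighborhood of its image is a disjoint union of translates of a small ball. Hence the monodromy group $W_1$ fixes the limit point. It has no nonzero invariant covectors, so $d\chi$ vanishes there. ∎

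**Corollary 4.5.** *The conclusion of Theorem 1 holds for $X/\Gamma$, if $X$ has a log canonical section and the finite group $\Gamma$ acts freely on $X\setminus x$.*

*Proof.* Both germs have depth $3$, so their deformations are those of their punctured neighborhoods [Sch]. Using an equivariant semi-universal family [Ri], we get $\operatorname{Def}(X/\Gamma)=\operatorname{Def}(X)^\Gamma$.

If $X_s/\Gamma$ is smooth, so is $X_s$, by purity of the branch locus. The general point of a smoothing component of $\operatorname{Def}(X/\Gamma)$ is thus a smooth point of $\operatorname{Def}(X)$. It lies on a unique, hence $\Gamma$-stable, smoothing component, with normalization $S$. The required normalization is the smooth germ $S^\Gamma$. ∎

## 5. The global case

We first locate $d\nu(T_0S)$ inside $T^1_X$. Let $U=X\setminus x$, let $L$ be the link, and let $M$ be the Milnor fiber of the component. Let $\pi\colon\widehat X\to X$ be a good resolution with exceptional divisor $E$.

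A generator $\Omega$ of $\omega_X$ identifies $T^1_X$ with $H^1(U;\Omega^2_U)$ [Sch]. As in [FL1, FL2], consider the image $K$ of
$$H^1(\widehat X;\Omega^2_{\widehat X}(\log E)(-E))\longrightarrow T^1_X,$$
which is independent of the resolution. There is also a surjection $\operatorname{per}\colon T^1_X\to H^3(L)$ [FL2, Theorem 2.1]. It is obtained by lifting a class to $\mathbb H^3(U;\Omega_U^{\ge2})$, and up to sign it is the first-order variation of $[\Omega]$.

**Proposition 5.1.** *Suppose that $X$ has a log canonical section or is unobstructed. Then:*

*(i) $K\subset d\nu(T_0S)$;*

*(ii) $\operatorname{per}(d\nu(T_0S))$ contains the image of $H^3(M)\to H^3(L)$.*

*Proof.* Both statements are clear if $X$ is unobstructed. Otherwise use the charts constructed above, and write $\Omega=dt\wedge\omega$. In the simple elliptic case, $\omega$ is the form with a simple pole along $E_\tau$ and a fixed choice of residue.

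(i) Choose $\widehat X$ so that $B=E+\widehat Z$ has simple normal crossings, where $\widehat Z$ is the strict transform of $Z$. Put $\mathcal K^k=\Omega^k_{\widehat X/\Delta}(\log B)(-B)$, so that $\mathcal K^2\cong\omega_{\widehat X}$. There are exact sequences
$$0\to\Omega^2_{\widehat X}(\log B)(-B)\to\Omega^2_{\widehat X}(\log E)(-E)\to\omega_{\widehat Z}\to0,$$
$$0\to\mathcal K^1\xrightarrow{\ d\log t\,\wedge\ }\Omega^2_{\widehat X}(\log B)(-B)\to\mathcal K^2\to0 .$$
By Grauert–Riemenschneider vanishing, a class in $K$ comes from some $\eta\in H^1(\mathcal K^1)$. For the same reason, $\eta$ lifts to $\eta'\in\mathbb H^2(\mathcal K^{\ge1})$.

On $U$, the class $\eta'/t$ defines a first-order deformation of $(U,t,\omega)$. The underlying deformation of $(X,t)$ is induced by a first-order deformation $\dot a$ of the central arc. By Proposition 1.3(ii), it suffices to find $\dot b$ with $\dot a=d\kappa(\dot b)$.

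*The cusp case.* The periods of a class in $\mathbb H^2(\mathcal K^\bullet)$ are $O(|y|^c)$ for some $c>0$. Indeed, by the local computation of [St], the cohomology sheaves of $\mathcal K^\bullet$ along $B$ are generated by logarithmic forms times positive fractional powers of $t$. Thus the residue of the Gauss–Manin connection has eigenvalues in $(0,1]$.

The variation of the periods of the deformed $2$-form is $\pm\eta'/y$. This form differs from the one induced from $T$ by a factor $1+\varepsilon g$, with $g\in\mathcal O_X$. Since $X$ is rational, $tg\omega$ is a section of $\mathcal K^2$. It follows that
$$\dot\Pi:=d\Pi(\dot a)=O(|y|^{c-1}).$$

Put $\dot b=d\Psi(d\varsigma(\dot\Pi))$, with $\varsigma$ as in Lemma 4.2. This is single-valued, and it is $O(|y|^{c-1})$ by Lemma 4.4. Hence it is holomorphic at $0$. By (P1), $d\kappa(\dot b)=\dot a$.

*The simple elliptic case.* Write $a(0,y)=(\tau(y),y^rp(y))$ with $p(0)\ne0$. Then $X$ is the hypersurface $z_0=y^r$ in the family of affine cones over the del Pezzo surfaces $(\tau(y),p(y))$, where $z_0$ cuts out the elliptic curve.

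Blow up the vertices. Near the strict transform of $Z$, the strict transform of $X$ has equation $\xi\xi'=y^r$ in coordinates $(\xi,\xi',v,y)$. Here $\xi$ is the fiber coordinate of the blowup, $\xi'$ defines the elliptic curve, and $v$ is a coordinate along it. Take $\widehat X$ to be the minimal resolution over this neighborhood.

There $\omega$ identifies $t^{-1}\mathcal K^1$ with the pullback of the locally free sheaf spanned by $\xi\partial_\xi-\xi'\partial_{\xi'}$ and $\partial_v$. The singularities are rational, so $\eta/t$ descends to a class in $H^1$ of this sheaf.

Restrict this class to $\{\xi'=0\}$, which is the simultaneous resolution of $X$ modulo $y^r$. We obtain a deformation of that resolution preserving its exceptional curve. Such deformations are induced by varying $\tau$. By versality we may therefore choose $\dot a=(\dot\tau,y^r\dot p)$, with $\dot\tau$ and $\dot p$ holomorphic.

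Now $(\dot\tau,\dot p)$ is a holomorphic vector field along the arc $(\tau,p)$ in the smooth space $T\setminus T_{\rm es}$. Write
$$b(0,y)=(o,(y^{r_i}x_i^\circ),y^{r_0}w^\circ),\qquad x_i^\circ(0)\ne0,\quad w^\circ(0)\ne0.$$
The map $\kappa$ is a submersion along $(o,(x_i^\circ),w^\circ)$. Lift $(\dot\tau,\dot p)$ there, and multiply the components of the lift by the same powers of $y$. This gives $\dot b$.

(ii) We claim that for every vanishing cycle $\beta$ of $t_\sigma$ there is a multivalued vector field $v_\beta$ along $b(0,\cdot)|_{\Delta^*}$ such that
$$d(\Pi\circ\kappa)(v_\beta)=\beta^\vee,\qquad v_\beta\to0\ \text{ as }y\to0.\tag{5.1}$$
For a cusp, take $v_\beta=d\Psi(\beta^\vee,\hat\beta)$ and apply Lemma 4.4.

In the simple elliptic case, the periods $\Pi=[\omega]$ record the restrictions of line bundles to $E_\tau$. Thus $\beta^\vee$ is a translation field on the ordered cover of one factor $\mathbb P^{k_i}$. Its image along the arc is bounded.

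If $x_i(0,0)=0$, this image lifts to a field of size $O(|x_i|)$, as required. Otherwise the map to $\mathbb P^{k_i}$ is holomorphic at the origin. Then, as in Lemma 4.4, $s_\beta$ fixes the limit point in the ordered cover, so the image of $\beta^\vee$ tends to zero. This proves the claim.

Let $L_Z\subset L$ be the link of $Z$. The restriction $H^2(L)\to H^2(L_Z)$ is zero, because $H^2(\widehat X)\to H^2(L)$ is onto and $H^2(\widehat Z)\to H^2(L_Z)$ is zero. By the Gysin and Wang sequences, every class in $H_3(L)$ is therefore swept out over a circle by a monodromy-invariant class $\gamma\in H_2(F)$, where $F$ is a fiber of $t$. Its period is $\oint\Pi(\gamma)\,dy$.

Suppose that this class annihilates $\operatorname{per}(d\nu(T_0S))$. Let $\varpi(y)$ be the differential of $\Pi(\gamma)\circ\kappa$ at $b(0,y)$, for $y\ne0$. By Proposition 1.3(ii), $\oint\varpi(\dot b)\,dy=0$ for every holomorphic $\dot b$. Hence $\varpi$ is holomorphic at $0$.

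By (5.1), $(\beta,\gamma)=-\varpi(v_\beta)\to0$. So $\gamma$ is orthogonal to all vanishing cycles, and the class it sweeps out vanishes in $H_3(M,F)$. Since $H_3(F)=0$, it vanishes in $H_3(M)$. This is the dual of (ii). ∎

*Proof of Theorem 2.* Let $\Sigma$ be a smoothing component of $\operatorname{Def}(Y)$, with smooth fiber $Y_s$. At each singular point $X_i$ it determines a smoothing component, with smooth normalization $S_i$, link $L_i$ and Milnor fiber $M_i$. Put
$$S=\prod_iS_i,\qquad \widetilde\Sigma=\operatorname{Def}(Y)\times_{\prod\operatorname{Def}(X_i)}S .$$
The map $\widetilde\Sigma\to\operatorname{Def}(Y)$ is finite, its image contains $\Sigma$, and it is an isomorphism over a general point of $\Sigma$. So it suffices to prove that $\widetilde\Sigma$ is smooth.

Consider the local-to-global sequence
$$0\to H^1(Y;T^0_Y)\to\mathbb T^1_Y\to\bigoplus_iT^1_{X_i}\to H^2(Y;T^0_Y),$$
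and let $\mathrm{Ob}$ be the cokernel of $T_0S\to H^2(Y;T^0_Y)$.

For a good resolution $\pi\colon\widehat Y\to Y$, put $\mathcal F=\Omega^2_{\widehat Y}(\log E)(-E)\otimes\pi^*\omega_Y^{-1}$. Since the singularities are rational, $\pi_*\mathcal F=T_Y^0$; see [FL2]. By the Leray sequence, the kernel of
$$H^2(Y;T^0_Y)\longrightarrow H^2(\widehat Y;\mathcal F)$$
is the image of the local subspaces $K_i$. Proposition 5.1(i) therefore gives an injection
$$\mathrm{Ob}\hookrightarrow\operatorname{Coker}\bigl(T_0S\to H^2(\widehat Y;\mathcal F)\bigr).\tag{5.2}$$

If $\omega_Y^{-1}$ is ample, then $H^2(\widehat Y;\mathcal F)=0$ by the vanishing theorem of Guillén, Navarro Aznar, Pascual Gainza and Puerta [PS, §7.3]. So $\mathrm{Ob}=0$. To lift an Artinian point of $\widetilde\Sigma$ across a small extension, first lift its image in $S$. The obstruction to gluing lies in $H^2(Y;T^0_Y)$, and it can be cancelled by changing that lift. Hence $\widetilde\Sigma$ is smooth.

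Now suppose that $Y$ is Calabi–Yau. Then $h^{1,0}$ and $h^{2,0}$ vanish for $\widehat Y$ and for $Y_s$. By the extension of reflexive forms and Serre duality, $H^0$ and $H^3$ vanish for both $T^0_Y$ and $T_{Y_s}$.

By semipurity, $H^4(Y)$ injects into $H^4(\widehat Y)$, so it has type $(2,2)$. Thus
$$H^2(\widehat Y;\mathcal F)=\operatorname{Gr}^2_FH^4(Y)=H^4(Y).$$
Comparing the Dolbeault and de Rham coboundaries identifies $T^1_{X_i}\to H^4(Y)$ with $\operatorname{per}$ followed by $H^3(L_i)\to H^4(Y)$.

By excision, $H^4(Y)=H^4(Y_s,\coprod M_i)$. Hence the cokernel of $\bigoplus H^3(M_i)\to H^4(Y)$ injects into $H^4(Y_s)$. Proposition 5.1(ii) and (5.2) now give
$$\dim\mathrm{Ob}\le b_4(Y_s)=h^2(T_{Y_s}).$$

By Wahl's formula, proved in [GL], $\dim S_i$ is the length of the cokernel of the map from relative vector fields on a one-parameter smoothing to vector fields on $X_i$. Therefore $\dim S=\chi(T^0_Y)-\chi(T_{Y_s})$, and
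$$\begin{aligned}\dim T_0\widetilde\Sigma&=h^1(T^0_Y)+\dim S-h^2(T^0_Y)+\dim\mathrm{Ob}\\&=h^1(T_{Y_s})-h^2(T_{Y_s})+\dim\mathrm{Ob}\ \le\ h^1(T_{Y_s}).\end{aligned}$$
On the other hand, $\dim\widetilde\Sigma\ge\dim\Sigma\ge h^1(T_{Y_s})$, by openness of versality and the Bogomolov–Tian–Todorov theorem. So $\widetilde\Sigma$ is smooth. ∎

## 6. A nonnormal example

*Proof of Theorem 3.* Take $d=6$ in Section 2, and fix $\tau$. The reduced fiber of $T$ is the cone of tensors $v\otimes w\in\mathbb C^2\otimes\mathbb C^3$. The discriminant in $\mathbb P^1\times\mathbb P^2$ is pulled back from four points of $\mathbb P^1$ and from the sextic dual to a plane cubic.

The singularity $X$ of the theorem corresponds to the arc $y^2\,v_0\otimes w_0$, with $([v_0],[w_0])$ outside the discriminant. Deform this arc to
$$\bigl((y-\varepsilon)v_0+v\bigr)\otimes\bigl((y+\varepsilon)w_0+w\bigr),\qquad(\varepsilon,v,w)\in\mathbb C\times\mathbb C^2\times\mathbb C^3 .$$
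A general arc in this family misses the vertex and is transverse to the discriminant, so the general threefold is smooth.

On the $\varepsilon$-axis the family depends only on $\varepsilon^2$. We may therefore choose its classifying map $r$ so that $r(\varepsilon,0,0)=r(-\varepsilon,0,0)$. The image of $r$ lies in a single smoothing component $\Sigma$.

For $\varepsilon\ne0$, the fiber over $s=r(\varepsilon,0,0)$ has a singular point above $y=\varepsilon$. Its smoothings in our family are fibered over a disc by affine del Pezzo surfaces of Euler number $6$.

For parameters near $(\varepsilon,0,0)$ this local fibration has four nodal fibers. For parameters near $(-\varepsilon,0,0)$ it has six. The two Milnor fibers therefore have Euler numbers $2$ and $0$.

If the germ $(\Sigma,s)$ were irreducible, its locus of smooth fibers would be connected and these numbers would agree. Hence $\Sigma$ is not normal at $s$. Since $s$ can be taken arbitrarily close to the origin, the germ $(\Sigma,0)$ is not normal. ∎

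## References

[Al] K. Altmann, *The versal deformation of an isolated toric Gorenstein singularity*, Invent. Math. 128 (1997).

[Bo] N. Bourbaki, *Groupes et algèbres de Lie*, Chapters IV–VI, Hermann, 1968.

[BNS] A. Bouthier, B. C. Ngô and Y. Sakellaridis, *On the formal arc space of a reductive monoid*, Amer. J. Math. 138 (2016).

[De] V. Deodhar, *On the root system of a Coxeter group*, Comm. Algebra 10 (1982).

[EF] P. Engel and R. Friedman, *Smoothings and rational double point adjacencies for cusp singularities*, arXiv:1609.08031.

[Fr] R. Friedman, *On the geometry of anticanonical pairs*, arXiv:1502.02560.

[FL1] R. Friedman and R. Laza, *Deformations of some local Calabi–Yau manifolds*, arXiv:2203.11738.

[FL2] R. Friedman and R. Laza, *Deformations of singular Fano and Calabi–Yau varieties*, arXiv:2203.04823.

[GL] G.-M. Greuel and E. Looijenga, *The dimension of smoothing components*, Duke Math. J. 52 (1985).

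[Gr] M. Gross, *Deforming Calabi–Yau threefolds*, Math. Ann. 308 (1997).

[GHK] M. Gross, P. Hacking and S. Keel, *Moduli of surfaces with an anti-canonical cycle*, Compos. Math. 151 (2015).

[Im] Y. Imagi, *Deformations of compact Calabi–Yau and Fano varieties with isolated singularities*, arXiv:2609.00758.

[Ka] V. Kac, *Infinite-dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.

[KM] S. Katz and D. Morrison, *Gorenstein threefold singularities with small resolutions via invariant theory for Weyl groups*, J. Algebraic Geom. 1 (1992).

[Lo1] E. Looijenga, *Invariant theory for generalized root systems*, Invent. Math. 61 (1980).

[Lo2] E. Looijenga, *Rational surfaces with an anti-canonical cycle*, Ann. of Math. 114 (1981).

[Me] J.-Y. Mérindol, *Les singularités simples elliptiques, leurs déformations, les surfaces de del Pezzo et les transformations quadratiques*, Ann. Sci. École Norm. Sup. 15 (1982).

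[Na1] Y. Namikawa, *On deformations of Calabi–Yau 3-folds with terminal singularities*, Topology 33 (1994).

[Na2] Y. Namikawa, *Deformation theory of Calabi–Yau threefolds and certain invariants of singularities*, J. Algebraic Geom. 6 (1997).

[NP] N. Nekrasov and V. Pestun, *Seiberg–Witten geometry of four dimensional N=2 quiver gauge theories*, arXiv:1211.2240.

[PS] C. Peters and J. Steenbrink, *Mixed Hodge structures*, Springer, 2008.

[Pi] H. Pinkham, *Deformations of algebraic varieties with $G_m$ action*, Astérisque 20 (1974).

[Ri] D. S. Rim, *Equivariant G-structure on versal deformations*, Trans. Amer. Math. Soc. 257 (1980).

[Sch] M. Schlessinger, *Rigidity of quotient singularities*, Invent. Math. 14 (1971).

[St] J. Steenbrink, *Limits of Hodge structures*, Invent. Math. 31 (1976).

[Vi] E. B. Vinberg, *Discrete linear groups generated by reflections*, Math. USSR Izv. 5 (1971).

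[Wu] B. J. Wuebben, *Smoothing Calabi–Yau threefolds with nodes and del Pezzo cone points*, arXiv:2610.35915.
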